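# Probability-preserving factors of nonsingular Bernoulli shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a probability-preserving system is a factor of some conservative nonsingular Bernoulli shift if and only if it is weakly mixing. It is a factor of all the nonstationary ones if and only if it is isomorphic to an i.i.d. system. Both statements hold already for type-III$_1$ shifts on two symbols with the Doeblin condition. Moreover, every conservative nonstationary Bernoulli shift, on any alphabet, has a nontrivial rigid probability-preserving factor, in addition to all i.i.d. factors.

**1. Introduction.** By a *system* we mean an invertible nonsingular transformation of a standard probability space. A *factor map* is a measurable equivariant map that sends the first measure to one equivalent to the second. An invertible factor map is an *isomorphism*. A system is *conservative* if it has no wandering set of positive measure, and *weakly mixing* if its product with every ergodic probability-preserving system is ergodic.

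Given probability measures $\rho_i$ on a standard Borel space $A$, the left-shift $T$ on $(A^{\mathbb Z},\rho)$, where $\rho=\bigotimes_{i\in\mathbb Z}\rho_i$, is a *Bernoulli shift*. All our Bernoulli shifts are nonsingular. The shift is *i.i.d.* if the $\rho_i$ coincide, and we call it *nonstationary* if $\rho$ is not equivalent to any i.i.d. measure. Let $B$ be the i.i.d. system with uniform marginals on $[0,1]$; every i.i.d. system is a factor of $B$. We use throughout the theorem of Berendschot and Vaes [2, Theorems A and 4.1] that conservative Bernoulli shifts are weakly mixing.

Kosloff and Soo [9, Theorem 1] proved that a Bernoulli shift on a finite alphabet with the *Doeblin condition* $\inf_{i,a}\rho_i(a)>0$ has a nontrivial i.i.d. factor. In [10] they obtained finitary i.i.d. factors with entropy arbitrarily close to $H(p)$ when the marginals converge to $p$, and left open whether a conservative shift can have measurable i.i.d. factors of larger entropy. They also showed there that a totally dissipative nonatomic system has every system as a factor. We therefore concentrate on conservative shifts, and ask which probability-preserving systems, i.i.d. or not, occur as their factors.

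A probability-preserving system $S$ is *rigid* if $S^{q_k}$ converges weakly to the identity for some $q_k\to\infty$. Rigid systems have zero entropy.

THEOREM 1 (Factors of a given shift). *Let $T$ be a conservative nonstationary Bernoulli shift on any standard Borel alphabet. There is a nontrivial, rigid, weakly mixing probability-preserving system $S$ such that $T\times S\times B$ is a factor of $T$. In particular, $S$ and all i.i.d. systems are factors of $T$.*

Ornstein [13] proved that factors of i.i.d. systems are isomorphic to i.i.d. systems. By Theorem 1, this fails for every other conservative Bernoulli shift, even if only probability-preserving factors are considered. Schmidt and Walters [14] showed that a properly ergodic system without an equivalent invariant probability has a nontrivial rigid set. The point here is that the rigid factor carries an invariant probability.

For $0<\delta\le 1/4$, let $\mathcal D_\delta$ be the class of conservative Bernoulli shifts on $\{0,1\}$ with $\rho_n(1)=\frac12+F(n)$, where
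$$0\le F\le\delta,\qquad F(n)=0\ \ (n<0),\qquad \lim_{n\to\infty}F(n)=0,\qquad \sum_nF(n)^2=\infty .$$
These shifts satisfy the Doeblin condition, and are of type III$_1$ by [3, Theorem B].

THEOREM 2 (Factors of some shift). *Fix $0<\delta\le1/4$. For a probability-preserving system $S$ the following are equivalent:*

(i) *$S$ is weakly mixing;*

(ii) *$S$ is a factor of a conservative Bernoulli shift;*

(iii) *$T\cong T\times S$ for some $T\in\mathcal D_\delta$ all of whose finite Cartesian powers are ergodic.*

Thus Chacon's transformation, the time-one map of a horocycle flow, and every non-Bernoulli $K$-automorphism are direct factors of conservative sequences of independent, nearly fair coin tosses. On the other hand, no system other than an i.i.d. one is a factor of all these shifts.

THEOREM 3 (Factors of all shifts). *Fix $0<\delta\le1/4$. For a probability-preserving system $S$ the following are equivalent:*

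(i) *$S$ is isomorphic to an i.i.d. system, possibly trivial or of infinite entropy;*

(ii) *$S$ is a factor of every conservative nonstationary Bernoulli shift;*

(iii) *$S$ is a factor of every shift in $\mathcal D_\delta$.*

A generic probability-preserving transformation is weakly mixing [5], so the next result shows that the shift in Theorem 2 must depend on $S$.

PROPOSITION 4. *The Lebesgue measure-preserving automorphisms of $[0,1]$ that are factors of a given conservative Bernoulli shift form a meagre set in the weak topology.*

We do not claim that our maps are finitary, and we do not describe all the factors of an individual shift.

**2. Proof of Theorem 1.** We separate the part of the argument that uses the product structure from a part that applies to general systems.

THEOREM 5. *A conservative nonstationary Bernoulli shift $T$ has no absolutely continuous invariant probability, and $T\cong T\times B$.*

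THEOREM 6. *If a system $T$ has no absolutely continuous invariant probability, then $T\times S$ is a factor of $T\times B$ for some nontrivial rigid probability-preserving system $S$.*

*Proof of Theorem 1.* We have $T\cong T\times B\times B$, and this factors onto $T\times S\times B$. The system $S$ is weakly mixing because it is a factor of $T$. ∎

**2.1. Radon–Nikodym derivatives.** For a system $(X,\mu,T)$ put
$$\omega_n=\frac{d(\mu\circ T^n)}{d\mu},\qquad \alpha(n)=\alpha(-n)=\int\sqrt{\omega_n}\,d\mu .$$
The system is conservative if and only if $\sum_{n\ge0}\omega_n=\infty$ almost everywhere. If it is conservative and ergodic, Hurewicz's theorem states that for $f\in L^1(\mu)$,
$$\frac{\sum_{n=0}^{N-1}\omega_n\, f\circ T^n}{\sum_{n=0}^{N-1}\omega_n}\longrightarrow\int f\,d\mu\quad\text{almost everywhere.}\tag{1}$$
See [1] for both facts.

LEMMA 7 (Avoidance). *Let $D=-D\subset\mathbb Z\setminus\{0\}$ and $X_D=\{x:\omega_n(x)<1\text{ for all }n\in D\}$. Then $\mu(X_D)\ge1-\sum_{n\in D}\alpha(n)$. For almost every $x$, no two elements of $\{n:T^nx\in X_D\}$ differ by an element of $D$.*

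*Proof.* The first claim follows from $\mu(\omega_n\ge1)\le\alpha(n)$, and the second from $\omega_n(x)\,\omega_{-n}(T^nx)=1$. ∎

**2.2. Switches.** Let $T$ be as in Theorem 5. We extract fair bits by a variant of the construction in [9, Section 2], which combines markers with von Neumann's trick. By Kakutani's theorem [8], there are positive densities $f_i=d\rho_i/d\rho_0$, and
$$\sum_i\int\big(\sqrt{f_{i+j}}-\sqrt{f_i}\big)^2d\rho_0<\infty\quad\text{for every }j.\tag{2}$$
Since $T$ is nonstationary, $\rho_0$ is not a point mass. Take $A_1\subset A$ with $0<\rho_0(A_1)<1$ and write $\xi_i=\mathbf 1[x_i\in A_1]$. Since $T$ is conservative and ergodic, almost surely every binary word occurs in $\xi$ infinitely often in both directions.

A *switch* is a pair of words $v=0^Lu$ and $v'=0^Lu'$ such that:

- $u$ and $u'$ begin and end with $1$ and do not contain $0^L$;
- $v'$ arises from $v$ by exchanging two unequal letters, say in positions $a$ and $b$, counted from $0$.

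Distinct occurrences of words from $\{v,v'\}$ cannot overlap. Otherwise the initial $0^L$ of the later occurrence would either lie inside the earlier one or cover its last letter.

Let $\Lambda(x)$ be the set of starting positions of these occurrences in $\xi$. Let $\tau_n$ exchange $x_{n+a}$ and $x_{n+b}$ if $n\in\Lambda(x)$, and fix $x$ otherwise. Performing any collection of these exchanges leaves $\Lambda(x)$ unchanged: old occurrences remain occurrences, and a new one would have to overlap an old one.

Let $\pi(x)$ be the result of performing the exchanges that turn every $v'$ into $v$. The map $\pi$ is equivariant, so it defines a factor $T'$ with measure $\rho'=\rho\circ\pi^{-1}$. The fibre over $x'$ is identified with $\{0,1\}^{\Lambda(x')}$ by the bits $s_n$ that record which word occurs at $n$. Let $\bar\rho$ be the measure that projects to $\rho'$ and makes these bits fair and independent on each fibre.

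LEMMA 8 (Fair bits). *The measures $\rho$ and $\bar\rho$ are equivalent.*

*Proof.* On $\{x:n\in\Lambda(x)\}$, the derivative $d(\rho\circ\tau_n)/d\rho$ equals
$$r_n(x)=\frac{f_{n+b}}{f_{n+a}}(x_{n+a})\cdot\frac{f_{n+a}}{f_{n+b}}(x_{n+b}).$$
Since $\pi\circ\tau_n=\pi$, the conditional measures of $\rho$ on the fibres have the same derivative under $\tau_n$. On a fibre, $r_n$ depends only on $s_n$. Hence the bits are conditionally independent, with odds $r_n(x)^{\pm1}$.

If $t_n$ denotes either of the two factors of $r_n$, then $\sum_n(\sqrt{t_n}-1)^2$ has finite expectation by (2). Thus $\sum_n(\log r_n)^2<\infty$ almost surely, and Kakutani's theorem applies on almost every fibre. ∎

The connection between the shift and finite permutations is well known in this subject; see [2, 3]. Lemma 8 gives a short proof of the form we need.

LEMMA 9 (Exchangeability). *Every $\sigma$-finite $T$-invariant measure $m\sim\rho$ is invariant under finite permutations of the coordinates.*

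*Proof.* Fix a switch. Let $h=dm/d\bar\rho$, and let $\hat h(x')$ be the lower median of $h$ under the fair measure on the fibre over $x'$. Since $T$ preserves the fair measures on the fibres, the derivative $d(\bar\rho\circ T)/d\bar\rho$ has the form $\omega'\circ\pi$. Invariance of $m$ gives $h(Tx)\,\omega'(\pi x)=h(x)$, and hence $\hat h(Tx')\,\omega'(x')=\hat h(x')$. So $h/(\hat h\circ\pi)$ is $T$-invariant, and thus constant. It follows that every $\tau_n$ preserves $m$.

Now let $\tau$ transpose the coordinates $i<j$, and consider a typical $x$ with $\xi_i\ne\xi_j$. Choose $c<i$ and $d>j$ with $\xi_c=\xi_d=1$, and take $L>d-c$. Read $\xi$ from the last occurrence of $0^L$ to the left of $c$ up to position $d$. This word and its image under $\tau$ form a switch. Therefore $\{\xi_i\neq\xi_j\}$ is covered, up to a null set, by countably many $\tau$-invariant sets on which $\tau$ preserves $m$.

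Letting $A_1$ range over a countable separating family, we see that $\tau$ preserves $m$ on $\{x_i\ne x_j\}$. Elsewhere $\tau$ is the identity. ∎

*Proof of Theorem 5.* By ergodicity, an absolutely continuous invariant probability would be equivalent to $\rho$ and ergodic. By Lemma 9 and de Finetti's theorem it would be i.i.d., which is excluded.

Use the switch $001011$, $001101$. Put $E'=\{x':0\in\Lambda(x')\}$ and $E=\pi^{-1}E'$. Suppose that $T'$ has a $\sigma$-finite invariant measure $m'\sim\rho'$. Adding fair bits gives a $T$-invariant measure $m\sim\rho$, which must be infinite. By Lemma 9, $m(E\cap T^{-n}E)$ is positive and independent of $n\ge6$. If $m(E)$ were finite, the mean ergodic theorem in $L^2(m)$ would force the Cesàro averages of these numbers to tend to zero. So $m'(E')=m(E)=\infty$.

Hence the conservative ergodic system $T'$ is either of type III, or of type II$_\infty$ with $E'$ of infinite measure. In both cases it is aperiodic. We use Hopf's comparison theorem (see [7]): in type III any two sets of positive measure, and in type II$_\infty$ any two sets of infinite measure, are related by a measurable bijection that moves points along orbits. So we can partition $E'$ into sets $E_1,E_2,\dots$ and find bijections $x'\mapsto T^{n_i(x')}x'$ from the whole space onto $E_i$, modulo null sets.

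For almost every $x'$, the map $(n,i)\mapsto n+n_i(T^nx')$ is then a bijection from $\mathbb Z\times\mathbb N$ onto $\Lambda(x')$. Relabelling the bits by this bijection is equivariant. It carries $\bar\rho$ to the product of $\rho'$ and the fair measure on $(\{0,1\}^{\mathbb N})^{\mathbb Z}$. By Lemma 8,
$$T\cong T'\times B\cong T'\times B\times B\cong T\times B.\qquad∎$$

The idea that the absence of an invariant probability gives unlimited room to move information along orbits goes back to Krengel's generator theorem [11].

**2.3. A rigid factor.** We make a process nearly periodic by overwriting it with copies of some of its blocks. Lemma 7 lets us do this while rarely changing the symbol at the origin.

*Proof of Theorem 6.* The unitary operator $f\mapsto\sqrt{\omega_1}\,f\circ T$ on $L^2(\mu)$ has no nonzero invariant vector $f$, since $|f|^2d\mu$ would be an invariant measure. By the mean ergodic theorem, the nonnegative numbers $\alpha(n)$ tend to zero along a set of density one.

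Regard $B$ as a sequence $U^0,U^1,\dots$ of independent i.i.d. uniform processes. Put $\varepsilon_k=2^{-k-4}$. We construct binary processes $Y^k$, equivariant functions of $(x,U^0,\dots,U^k)$, with the following property: the conditional law $\nu_k$ of $Y^k$ given $x$ does not depend on $x$, and is the law of a finite-range coding of an i.i.d. process. Let $Y^0$ consist of fair bits read from $U^0$.

Suppose that $Y^k$ and integers $q_0,\dots,q_{k-1}$ have been defined. Choose $r$ so that under $\nu_k$ sets of coordinates at distance greater than $r$ are independent. Put $N=\max(k,q_0,\dots,q_{k-1})$ and $M=1/\varepsilon_k$. Take $L$ large, and then $q=q_k$ much larger, such that
$$\sum_{n\in D}\alpha(n)\le\varepsilon_k,\qquad\text{where } D=\{mq+s:1\le|m|<M,\ |s|<L\}.$$
For fixed $L$, this holds for a set of $q$ of density one.

By Rokhlin's lemma, a finite-range coding of $U^{k+1}$ selects disjoint intervals of length $Mq$ that cover the origin with probability as close to one as we wish. In a selected interval starting at $t$, define the *chunks*
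$$I_{m,j}=t+mq+j(L+r)+[0,L),\qquad 0\le m<M,\quad 0\le j<\lfloor q/(L+r)\rfloor .$$
Any two chunks are at distance greater than $r$. We choose $L$, $q$ and the coding so that $[0,N]$ lies in a single chunk with probability at least $1-\varepsilon_k$.

Fix a selected interval and an index $j$. By Lemma 7, at most one of $I_{0,j},\dots,I_{M-1,j}$ meets $\{n:T^nx\in X_D\}$. Call that chunk the *original*; if there is none, let $I_{0,j}$ be the original. Define $Y^{k+1}$ on each of these $M$ chunks to be a copy of $Y^k$ on the original. Outside all chunks, set $Y^{k+1}=0$.

Given $x$ and $U^{k+1}$, the contents of the originals are independent, each distributed as an $L$-block of $\nu_k$. So the conditional law $\nu_{k+1}$ does not depend on $x$. It can also be generated by attaching independent $L$-blocks to the starting points of the selected intervals, so it is a finite-range coding of an i.i.d. process. Furthermore:

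(a) $\mathbb P(Y_0^{k+1}\ne Y^k_0)\le2\varepsilon_k$, because a chunk containing $0$ is an original whenever $x\in X_D$;

(b) the marginals of $\nu_k$ and $\nu_{k+1}$ on $[0,N]$ are within $\varepsilon_k$ in total variation;

(c) $\nu_{k+1}(y_0\ne y_{q_k})\le\varepsilon_k+1/M=2\varepsilon_k$.

By (a) and the Borel–Cantelli lemma, $Y_0^k$ is almost surely eventually constant. By equivariance and nonsingularity, the same holds at every coordinate. The limit $Y$ is equivariant, and its conditional law given almost every $x$ is the stationary measure $\nu=\lim_k\nu_k$. Thus $(x,Y)$ has law $\mu\otimes\nu$.

By (b) and (c), we have $|\nu(y_0=1)-\frac12|\le\frac18$ and $\nu(y_0\ne y_{q_k})\le3\varepsilon_k$. So the shift with measure $\nu$ is nontrivial and rigid. ∎

REMARK 10. A single $S$ serves in Theorem 1 for any countable family of shifts. Choose $q_k$ to work for the first $k$ of them, and begin the construction for the $j$th shift at stage $j$, with a finite-range coding of law $\nu_j$. So no countable family can replace $\mathcal D_\delta$ in Theorem 3. ◊

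**3. Proof of Theorem 2.** Clearly (iii) implies (ii). Weak mixing passes to factors, so (ii) implies (i).

Let $S$ be weakly mixing. Using a countable separating family of sets, realize $S$ as the shift on arrays $y=(y_n^i)\in(\{0,1\}^{\mathbb N})^{\mathbb Z}$ with law $\nu$. We call $n$ the *site* and $i$ the *row*. Furstenberg's multiple weak mixing theorem [4, Chapter 4] states that for measurable sets $C_0,\dots,C_l$,
$$\nu\Big(\bigcap_{m=0}^lS^{-mq}C_m\Big)\to\prod_{m=0}^l\nu(C_m)$$
as $q\to\infty$ along a set of density one. We build a Bernoulli shift whose returns are essentially confined to neighbourhoods of progressions along which $S$ looks independent.

**3.1. The product measure.** Set $M_0=q_0=1$. We choose integers $q_1,q_2,\dots$ inductively, with $q_k$ a multiple of the even number $R_k$ below, and write $P_k=q_k/R_k$. The following numbers depend only on $q_1,\dots,q_{k-1}$:
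$$\begin{gathered}\Sigma_k=\sum_{j<k}P_j,\qquad R_k=2^kM_{k-1}q_{k-1},\qquad M_k=2^{k(\Sigma_k+1)},\\ H_k=4\lceil\log(2^kM_kR_k)\rceil,\qquad N_k=H_kR_k.\end{gathered}$$
Define a square wave on $\mathbb Z$ by
$$F_k=(M_kq_k)^{-1/2}\,\mathbf 1_{W_k},\qquad W_k=\bigcup_{j=0}^{M_kP_k-1}\big(jq_k+[0,q_k/2)\big).$$
We require:

(A) $q_k>3N_k$ and $\|F_k\|_\infty\big(1+\sum_{j<k}\|F_j\|_1\big)\le\delta2^{-k}$;

(B) $N_{k+1}e^{-P_k/2}\le2^{-k}$;

(C) under $\nu$, the restrictions of the first $k$ rows to the windows $mq_k+[-N_k,N_k]$, $|m|\le H_kM_k$, have a joint law within $2^{-k}$ in total variation of the product of their laws.

Condition (A) holds for all large $q_k$. So does (B), since $N_{k+1}=O(q_k^2)$ while $P_k$ grows linearly in $q_k$. Condition (C) holds on a set of density one, since the number and length of the windows do not depend on $q_k$. So a suitable $q_k$ exists. Note that $N_{k+1}\ge q_k>3N_k$.

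Let $F=\sum_kF_k$, and let $T$ be the shift with marginals $\rho_n(1)=\frac12+F(n)$. Put
$$G_k=\{mq_k+r:|m|\le H_kM_k,\ |r|\le N_k\},\qquad D_k=[-N_{k+1},N_{k+1}]\setminus G_k .$$

LEMMA 11. *The shift $T$ belongs to $\mathcal D_\delta$, its finite Cartesian powers are ergodic, and $\sum_k\sum_{n\in D_k}\alpha(n)<\infty$.*

*Proof.* By (A), we have $0\le F\le\delta$ and $F(n)\to0$. By (B), $\|F\|_2^2\ge\|F_k\|_2^2=P_k/2\to\infty$.

Let $\psi(n)=\|F(\cdot+n)-F\|_2^2$, and define $\psi_k$ from $F_k$ in the same way. Write $n=mq_k+r$ with $|r|\le q_k/2$. Then $|W_k\cap(W_k+n)|=(M_kP_k-|m|)_+\,(q_k/2-|r|)$, so
$$\psi_k(n)=P_k\Big[1-\Big(1-\frac{|m|}{M_kP_k}\Big)_+\Big(1-\frac{2|r|}{q_k}\Big)\Big].$$
With $t=\max(|m|/M_k,\,|r|/R_k)$, this gives
$$\min(P_k,t)\le\psi_k(n)\le\min\Big(P_k,\ \frac{|m|}{M_k}+\frac{2|r|}{R_k}\Big).\tag{3}$$
The triangle inequality for symmetric differences also gives $\psi_k(n)\le|n|\,\psi_k(1)=2|n|/R_k$. Expanding the square and using (A), we get
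$$\Big|\psi(n)-\sum_k\psi_k(n)\Big|\le4\sum_{j<k}\|F_j\|_1\|F_k\|_\infty\le1.\tag{4}$$
In particular $\psi(1)<\infty$, so $T$ is nonsingular by Kakutani's theorem.

For $p,p'\in[\frac12,\frac34]$ we have
$$\sqrt{pp'}+\sqrt{(1-p)(1-p')}\le1-\tfrac12(p-p')^2,\qquad \frac{p^2}{p'}+\frac{(1-p)^2}{1-p'}\le1+6(p-p')^2 .$$
Multiplying over the coordinates and applying Fatou's lemma yields
$$\alpha(n)\le e^{-\psi(n)/2},\qquad\int\omega_n^{-1}\,d\rho\le e^{6\psi(n)}.\tag{5}$$

We deduce conservativity from the negative moments, in the spirit of [16, Proposition 4.1]. Let $Q_k=\{q_k,2q_k,\dots,M_kq_k\}$. For $n\in Q_k$ we have $\psi_j(n)\le P_j$ if $j<k$, $\psi_k(n)\le1$, and $\psi_j(n)\le2^{1-j}$ if $j>k$. So $\psi(n)\le\Sigma_k+3$. If $\omega_n^{(d)}$ denotes the derivative for the $d$th Cartesian power, the Cauchy–Schwarz inequality gives
$$\mathbb E\Big(\sum_{n\ge0}\omega^{(d)}_n\Big)^{-1}\le M_k^{-2}\sum_{n\in Q_k}\mathbb E\big(\omega_n^{(d)}\big)^{-1}\le M_k^{-1}e^{6d(\Sigma_k+3)}\to0 .$$
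Each power is thus a conservative Bernoulli shift, and hence ergodic.

Finally, if $n\in D_k$, then $t>H_k$. For $s\ge1$, at most $9s^2M_kR_k$ pairs $(m,r)$ have $t\le s$. By (3)–(5) and (B),
$$\sum_{n\in D_k}\alpha(n)\le 4N_{k+1}e^{-P_k/2}+18M_kR_k\sum_{s\ge H_k}(s+1)^2e^{-s/2}=O(2^{-k}),$$
because the last sum is $O(e^{-H_k/4})$. ∎

**3.2. Clusters.** We produce $S$ from independent finite pieces, which are merged and slightly corrected at each stage. The scheme is modelled on almost block independence [15], with sparse sets in place of intervals.

Let $X_k$ be the set given by Lemma 7 for $\bigcup_{j\ge k}D_j$, and let $\Lambda_k(x)=\{n:T^nx\in X_k\}$. By Lemma 11 and nonsingularity, the sets $\Lambda_k(x)$ increase to $\mathbb Z$ for almost every $x$. If two points of $\Lambda_k(x)$ are within $N_{k+1}$ of each other, their difference lies in $G_k$. Since $q_k>3N_k$, two points within $2N_k$ are in fact within $N_k$.

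Thus $|n-n'|\le N_k$ is an equivalence relation on $\Lambda_k(x)$. We call its classes *$k$-clusters*. Each $k$-cluster lies in a $(k+1)$-cluster, and every finite subset of $\mathbb Z$ lies in a single $k$-cluster once $k$ is large.

Let $C$ be a $(k+1)$-cluster and $n_0\in C\cap\Lambda_k(x)$. The $k$-clusters in $C$ are exactly the nonempty intersections of $C\cap\Lambda_k(x)$ with the windows of (C), translated by $n_0$. Consequently:

(6) *Under $\nu$, the restrictions of the first $k$ rows to the $k$-clusters in $C$ have a joint law within $2^{-k}$ of the product of their laws.*

LEMMA 12 (Lifting). *Let $p_1:Z_1\to Z$ and $p_2:Z_2\to Z$ be measurable maps from standard probability spaces to a standard Borel space, with nonatomic conditional measures on the fibres. If their laws are within $\varepsilon$ in total variation, then there is a measure-preserving isomorphism $\Phi:Z_1\to Z_2$ such that $p_2\circ\Phi=p_1$ with probability at least $1-\varepsilon$.*

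*Proof.* Write the two laws as $f_1\sigma$ and $f_2\sigma$. By Rokhlin's theorem on measurable partitions, $Z_i$ is isomorphic over $Z$ to $\{(z,t):0<t<f_i(z)\}$ with the measure $\sigma\otimes\mathrm{Leb}$. Let $\Phi$ be the identity on the intersection of these two regions, which has measure at least $1-\varepsilon$. The two remainders are nonatomic and have equal mass, so they are isomorphic. ∎

*Proof of Theorem 2.* It remains to prove that (i) implies (iii). By Lemma 11 and Theorem 5, it suffices to show that $T\times B\cong T\times S\times B$. Realize $B$ as an array of independent uniform variables indexed by $\mathbb Z\times\mathbb N$.

For every $k$-cluster $C$ we define a measure-preserving isomorphism
$$\Phi_{k,C}:[0,1]^{C\times\{1,\dots,k\}}\to(\{0,1\}\times[0,1])^{C\times\{1,\dots,k\}}.$$
Here the domain carries Lebesgue measure, and the range carries the corresponding marginal of $\nu\otimes\mathrm{Leb}$.

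For $k=1$ take any isomorphism. For a $(k+1)$-cluster $C$, let $Z$ be the product of the ranges of the maps $\Phi_{k,C'}$ over the $k$-clusters $C'\subset C$. Let $p_1$ apply these maps to the appropriate coordinates of the domain, and let $p_2$ be restriction from the range. Row $k+1$ makes the fibres nonatomic. By (6) and Lemma 12, we can choose $\Phi_{k+1,C}$ so that it extends all the $\Phi_{k,C'}$ with probability at least $1-2^{-k}$.

We make these choices depend only on the translation class of the cluster together with its nested subclusters. This is possible because $\nu$ is stationary. There are countably many classes, so the choices are measurable in $x$.

Fix a typical $x$. For large $k$, let $C_k$ be the $k$-cluster containing $0$. Write $\Phi_k=\Phi_{k,C_k}$, and let $|_k$ denote restriction to $C_k\times\{1,\dots,k\}$. By the Borel–Cantelli lemma, for almost every $u$ there is a unique array $\Phi^x(u)$ with
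$$\Phi^x(u)|_k=\Phi_k(u|_k)\quad\text{for all large }k.$$
Its law is $\nu\otimes\mathrm{Leb}$, as one sees from the finite-dimensional marginals.

Since the $\Phi_k$ are measure-preserving isomorphisms, $\Phi_{k+1}^{-1}$ also extends $\Phi_k^{-1}$ with probability at least $1-2^{-k}$. So there is likewise a measure-preserving map $\Psi^x$ with $\Psi^x(v)|_k=\Phi_k^{-1}(v|_k)$ for all large $k$, almost surely. These two identities show that $\Phi^x$ and $\Psi^x$ are mutually inverse.

Finally, $(x,u)\mapsto(x,\Phi^x(u))$ is equivariant, because $0$ and $1$ eventually lie in the same cluster. It is the required isomorphism. ∎

**3.3. No shift is universal.**

*Proof of Proposition 4.* Let $(E_i)$ be dense in the measure algebra of $\rho$, and put $c_i=\min(\rho(E_i),1-\rho(E_i))$. We measure frequencies in $[0,N)$ with the weights $\omega_n(x)$, as in (1).

The product of $T$ and the rotation on $\mathbb Z/p\mathbb Z$ is conservative and ergodic. Apply (1) to this product. For each binary sequence $z$ of period $p$, the frequency of $\{n:\mathbf 1_{E_i}(T^nx)\ne z_n\}$ then converges almost surely to a limit that is at least $c_i$. Choose $N_p\ge p$ so that, outside a set of measure $2^{-p}$, this frequency in $[0,N_p)$ exceeds $c_i-1/p$ for all $i\le p$ and all such $z$.

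Let $C=[0,\frac12]$. Let $O_p$ be the set of automorphisms $S$ for which $(\mathbf 1_C(S^ny))_{0\le n<N_p}$ has period $p$ with probability greater than $1-2^{-p}$. This set is open and contains every $S$ with $S^p=\mathrm{id}$. Periodic automorphisms are dense [5], so a generic $S$ belongs to infinitely many $O_p$.

Suppose that $\phi$ is a factor map from $T$ to such an $S$. Then $E=\phi^{-1}C$ has measure in $(0,1)$, so $\rho(E\triangle E_i)<c_i$ for some $i$. By the Borel–Cantelli lemma, for almost every $x$ and all large $p$ with $S\in O_p$, the frequency of visits to $E\triangle E_i$ in $[0,N_p)$ exceeds $c_i-1/p$. This contradicts (1). ∎

**4. Some tools for the proof of Theorem 3.** Fix an ergodic stationary measure $\nu$ on $\Gamma^{\mathbb Z}$, where $\Gamma$ is finite. Let $\Omega=(\{-1,1\}^{\mathbb N})^{\mathbb Z}$, and let $\gamma$ make all the coordinates $x_n^i$ fair and independent. A function or set is *local* if it depends on finitely many of the $x_n^i$. For a local function $h\ge0$, define
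$$\Delta(h)=\inf_{\lambda,g}\int h(x)\,\mathbf 1[g(x)\ne y_0]\,d\lambda(x,y).$$
Here $\lambda$ ranges over the shift-invariant joinings of $\gamma$ and $\nu$, and $g:\Omega\to\Gamma$ ranges over local functions. We call the integral the *cost* of $(\lambda,g)$ for $h$.

Thus $\Delta(1)$ is the $\bar d$-distance from $\nu$ to the local codings of $\gamma$. We show that a slowly varying weight does not make $\nu$ easier to approximate. We use Marton's inequality [12]: a probability $Q$ on a product of $n$ finite sets can be coupled with any product probability $Q'$ so that the expected number of disagreements is at most $\sqrt{n\,\mathrm{KL}(Q\|Q')/2}$.

LEMMA 13 (Patching). *Let $h\ge0$ be a local function of rows $1,\dots,k$, and let $\eta>0$. There is $\beta>0$ such that every local set $E$ that depends only on row $k+1$ and has $\gamma(E\triangle T^{-1}E)\le\beta$ satisfies*
$$\Delta(h\mathbf 1_E)\ge\gamma(E)\Delta(h)-\eta .$$

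*Proof.* We combine an arbitrary approximation on $E$ with a nearly optimal one off $E$. By scaling, assume that $h\le1$, and put $\varepsilon=\eta/5$.

Choose $(\lambda^0,g^0)$ with cost $c^0\le\Delta(h)+\varepsilon$ for $h$. By ergodic decomposition we may take $\lambda^0$ ergodic. Choose $s\ge k$ and $r$ so that $h$ and $g^0$ depend only on rows $1,\dots,s$ and on sites in $[-r,r]$. For $(x^0,y)$ with law $\lambda^0$, put
$$f_i^0=h(T^ix^0)\,\mathbf 1[g^0(T^ix^0)\ne y_i].$$
Let $V_i$ consist of $y_i$ and the first $s$ rows of $x^0$ at site $i$, and let $\bar H$ be the entropy rate of $V$. Take $m\ge2r/\varepsilon$ so large that
$$\mathbb E\Big|\frac1m\sum_{i=1}^mf_i^0-c^0\Big|\le\varepsilon,\qquad\frac{\log2+H(V_1,\dots,V_m)}m-\bar H\le\frac{\varepsilon^2}{(2r+1)^2}.\tag{7}$$
Set $\beta=\varepsilon/m$. Let $E$ be as in the statement, and let $(\lambda^1,g^1)$ be any pair, with cost $c^1$ for $h\mathbf 1_E$. In this proof, the superscripts in $x^0$ and $x^1$ label two different arrays.

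*Step 1: a coupling.* Let $n$ be a multiple of $m$, and cut $[1,n]$ into blocks of length $m$. Sample $(x^1,y^1)$ from $\lambda^1$ and put $e_i=\mathbf 1_E(T^ix^1)$. Let $J$ be the union of the blocks on which $e$ vanishes, and let $W=(J,\,y^1|_{[1,n]\setminus J})$.

Draw $y$ afresh from the conditional law of $y^1$ given $W$. Then draw $x^0$ afresh from the $\lambda^0$-conditional law given $y$. The pair $(x^0,y)$ has law $\lambda^0$ and is conditionally independent of $x^1$ given $W$. Also $y=y^1$ on $[1,n]\setminus J$.

Let $Q$ be the law of $(J,V_1,\dots,V_n)$. Let $Q'$ be the product of the law of $J$ and the laws of the $n/m$ blocks of $V$. Since $H(J)\le(n/m)\log2$ and $H(V_1,\dots,V_n)\ge n\bar H$, we obtain from (7) that
$$\mathrm{KL}(Q\|Q')=H(J)+\frac nmH(V_1,\dots,V_m)-H(J,V_1,\dots,V_n)\le\frac{n\varepsilon^2}{(2r+1)^2}.$$

Let $\zeta$ be the first $s$ rows of $x^0$ on $J$. The pair $(W,\zeta)$ is a function of $(J,V_1,\dots,V_n)$, and under $Q'$ the conditional law of $\zeta$ given $W$ is uniform. By data processing and the chain rule, the expected divergence of the true conditional law of $\zeta$ given $W$ from the uniform law is at most $\mathrm{KL}(Q\|Q')$.

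Apply Marton's inequality conditionally on $W$, and then Jensen's inequality. Using only $(W,\zeta)$ and fresh randomness, we obtain an array $\tilde\zeta$ that is uniform given $W$ and differs from $\zeta$ at no more than $n\varepsilon/(2r+1)$ sites on average. By conditional independence, $\tilde\zeta$ is still uniform given $(W,x^1)$. Complete it with fresh fair signs to $\tilde x\in\Omega$. Then $(x^1,\tilde x)$ has law $\gamma\otimes\gamma$.

*Step 2: a competitor for $\Delta(h)$.* At every site $i$ with $e_i=0$, exchange the first $k$ rows of $x^1$ and $\tilde x$. Call the result $(x,x')$. Since $e$ depends only on row $k+1$ of $x^1$, this exchange is an equivariant, finite-range involution that preserves $\gamma\otimes\gamma$.

Let $g$ equal $g^1(x^1)$ if $e_0=1$, and $g^0(\tilde x)$ otherwise. This is a local function of $(x,x')$. We may list the rows of $(x,x')$ as the rows of one point of $\Omega$, beginning with the first $k$ rows of $x$. Put
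$$f_i=h(T^ix)\,\mathbf 1[g(T^ix,T^ix')\ne y_i].$$
Average the law of $(x,x',y)$ over the shifts by $1,\dots,n$. As $n\to\infty$, every limit point is a joining of $\gamma$ and $\nu$. The integrand $f_0$ is continuous, so
$$\Delta(h)\le\limsup_n\frac1n\sum_{i=1}^n\mathbb Ef_i .$$

*Step 3: its cost.* Discard the following sites of $[1,n]$:

- those $i$ for which $[i-r,i+r]$ is not contained in one block;
- those in blocks on which $e$ is not constant;
- those within distance $r$ of a disagreement between $\zeta$ and $\tilde\zeta$.

Each of the three sets has expected size at most $\varepsilon n$.

At a remaining site outside $J$, we have $f_i=h(T^ix^1)\,e_i\,\mathbf 1[g^1(T^ix^1)\ne y^1_i]$. These sites contribute at most $nc^1$ in expectation. At a remaining site in $J$, we have $f_i=f_i^0$. By (7), these sites contribute at most $c^0\,\mathbb E|J|+\varepsilon n$, and $\mathbb E|J|\le n(1-\gamma(E))$. Hence
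$$\Delta(h)\le c^1+(1-\gamma(E))(\Delta(h)+\varepsilon)+4\varepsilon .$$
Therefore $c^1\ge\gamma(E)\Delta(h)-5\varepsilon$. ∎

LEMMA 14 (Small biases). *Let $h$ be as in Lemma 13 and let $a>0$. For an interval $I$ of length $\ell>a^2$, put $\theta=a/\sqrt\ell$ and $w=\prod_{n\in I}(1+\theta x_n^{k+1})$. Then $\liminf_{\ell\to\infty}\Delta(hw)\ge\Delta(h)$, uniformly in the position of $I$.*

*Proof.* We have $\int w\,d\gamma=1$ and $\int w^2d\gamma\le e^{a^2}$. The level sets $E_t=\{w>t\}$ satisfy
$$\int_0^\infty\gamma(E_t\triangle T^{-1}E_t)\,dt=\|w-w\circ T\|_1\le2\theta .$$
Given $\eta$, Lemma 13 therefore applies to $E_t$ for all $t$ outside a set of length at most $2\theta/\beta$. Since $\Delta$ is an infimum of positive linear functionals, for every $t_0>0$ we get
$$\Delta(hw)\ge\int_0^{t_0}\Delta(h\mathbf 1_{E_t})\,dt\ge\Delta(h)\Big(1-\frac{e^{a^2}}{t_0}-\frac{2\theta}\beta\Big)-\eta t_0 .$$
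Let $\ell\to\infty$, then $\eta\to0$, and then $t_0\to\infty$. ∎

**5. The proof of Theorem 3.** As in Hamachi's construction [6], we introduce biases on widely separated scales. Lemma 14 lets us keep the weighted distance $\Delta$ bounded away from zero throughout.

*Proof of Theorem 3.* Theorem 1 shows that (i) implies (ii), and (ii) clearly implies (iii). Suppose that (iii) holds and (i) fails. The class $\mathcal D_\delta$ is nonempty by Theorem 2, so $S$ is ergodic.

We use three theorems of Ornstein [13]: the property of being isomorphic to an i.i.d. system passes to factors, to $\bar d$-limits of finite-valued processes, and to increasing joins of factors. By the last of these, $S$ has a finite-valued factor process $\nu$ without this property. By the first two, $\kappa:=\Delta(1)/2$ is positive. We construct a shift in $\mathcal D_\delta$ that does not have $\nu$ as a factor.

Enumerate the local functions $\Omega\to\Gamma$ as $g_1,g_2,\dots$. Set $h_1=1$ and $N_1=1$. At stage $k\ge2$ we choose an interval $I_k$ of positive integers, of length $\ell_k$, and put
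$$\theta_k=2^k/\sqrt{\ell_k},\qquad w_k=\prod_{n\in I_k}(1+\theta_kx_n^k),\qquad h_k=h_{k-1}w_k .$$
By Lemma 14 and induction, we can take $\ell_k$ so large that
$$\Delta(h_k)>\kappa\qquad\text{and}\qquad\theta_k\le\delta2^{-k}/N_{k-1}.$$
We place $I_k$ to the right of the earlier intervals, and of all sites on which the local sets $G_j$ from earlier stages depend.

Next we choose an integer $N_k\ge\max(N_{k-1},\,k\max h_k/\min h_k)$, a local set $G_k\subset\Omega$, and a set $G_k'\subset\Gamma^{\mathbb Z}$. We require that $\int_{G_k}h_k\,d\gamma\ge1-2^{-k}$, that $\nu(G_k')\ge1-2^{-k}$, and that
$$\sum_{n=0}^{N_k-1}h_k(T^nx)\,\mathbf 1[g_j(T^nx)\ne y_n]\ge\kappa\sum_{n=0}^{N_k-1}h_k(T^nx)\tag{8}$$
for all $x\in G_k$, $y\in G'_k$ and $j\le k$.

To see that this is possible, note that (8) holds whenever $N_k$ is large and the length-$N_k$ empirical measures of $x$ and $y$ lie in sufficiently small neighbourhoods of $\gamma$ and $\nu$. Otherwise, a limit of joint empirical measures would be a joining with cost at most $\kappa\int h_k\,d\gamma=\kappa<\Delta(h_k)$. Take such neighbourhoods defined by finitely many local functions, and let $G_k$ and $G_k'$ be the corresponding sets of points. By the ergodic theorem, their measures tend to one as $N_k\to\infty$.

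Let $\mu$ make the signs $x_n^i$ independent, with mean $\theta_i$ if $i\ge2$ and $n\in I_i$, and mean zero otherwise. Since $\sum_k\theta_k^2<\infty$, Kakutani's theorem shows that $\mu$ defines a nonsingular Bernoulli shift on the alphabet $\{-1,1\}^{\mathbb N}$, with
$$\omega_n=\prod_{j\ge2}\frac{w_j\circ T^n}{w_j}.$$
The logarithm of the $j$th factor is at most $3|n|\theta_j$ in absolute value. By the choice of the $\theta_j$,
$$\frac12\,\frac{h_k(T^nx)}{h_k(x)}\le\omega_n(x)\le2\,\frac{h_k(T^nx)}{h_k(x)}\qquad\text{for }0\le n<N_k.\tag{9}$$
In particular $\sum_{n=0}^{N_k-1}\omega_n\ge k/2$. So the shift is conservative, and hence ergodic.

Suppose that $\phi$ is a factor map from $\mu$ to $\nu$. Choose $j$ such that the set $E=\{x:g_j(x)\ne\phi(x)_0\}$ has $\mu(E)<\kappa/4$. By the placement of the intervals, $\mu(G_k)=\int_{G_k}h_k\,d\gamma$. Since $\mu\circ\phi^{-1}\sim\nu$, the Borel–Cantelli lemma shows that for $\mu$-almost every $x$, we have $x\in G_k$ and $\phi(x)\in G'_k$ for all large $k$. For such $k\ge j$, (8) and (9) give
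$$\sum_{n=0}^{N_k-1}\omega_n(x)\mathbf 1_E(T^nx)\ge\frac\kappa4\sum_{n=0}^{N_k-1}\omega_n(x).$$
This contradicts (1). So $\nu$ is not a factor of $\mu$.

It remains to pass to two symbols. At each site $n$, let $i$ be the first row with $x_n^i=1$, and put $z_n=\mathbf 1[x_n^{i+1}=1]$. Under $\mu$ the $z_n$ are independent. They are fair outside $\bigcup_kI_k$, and for $n\in I_k$,
$$\mu(z_n=1)=\tfrac12+2^{-(k-1)}\,\frac{\theta_k}2=\tfrac12+\ell_k^{-1/2}.$$
These biases are at most $\delta$ and tend to zero, and each $I_k$ contributes $1$ to the sum of their squares. The resulting shift is nonsingular and conservative, being a factor of $\mu$, so it belongs to $\mathcal D_\delta$. It does not have $\nu$ as a factor, and therefore does not have $S$ as a factor. This contradicts (iii). ∎

**References**

[1] J. Aaronson, *An Introduction to Infinite Ergodic Theory*, Amer. Math. Soc., 1997.

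[2] T. Berendschot and S. Vaes, *Bernoulli actions of type III$_0$ with prescribed associated flow*, arXiv:2106.02471.

[3] M. Björklund, Z. Kosloff and S. Vaes, *Ergodicity and type of nonsingular Bernoulli actions*, Invent. Math. 224 (2021); arXiv:1901.05723.

[4] H. Furstenberg, *Recurrence in Ergodic Theory and Combinatorial Number Theory*, Princeton Univ. Press, 1981.

[5] P. R. Halmos, *Lectures on Ergodic Theory*, Math. Soc. Japan, 1956.

[6] T. Hamachi, *On a Bernoulli shift with nonidentical factor measures*, Ergodic Theory Dynam. Systems 1 (1981).

[7] T. Hamachi and M. Osikawa, *Ergodic Groups of Automorphisms and Krieger's Theorems*, Sem. Math. Sci. 3, Keio Univ., 1981.

[8] S. Kakutani, *On equivalence of infinite product measures*, Ann. of Math. 49 (1948).

[9] Z. Kosloff and T. Soo, *Some factors of nonsingular Bernoulli shifts*, arXiv:2010.04636.

[10] Z. Kosloff and T. Soo, *Sinai factors of nonsingular systems: Bernoulli shifts and Anosov flows*, J. Mod. Dyn. 20 (2024), 597–634.

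[11] U. Krengel, *Transformations without finite invariant measure have finite strong generators*, in: Contributions to Ergodic Theory and Probability, Springer, 1970.

[12] K. Marton, *Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration*, Ann. Probab. 24 (1996).

[13] D. S. Ornstein, *Ergodic Theory, Randomness, and Dynamical Systems*, Yale Univ. Press, 1974.

[14] K. Schmidt and P. Walters, *Mildly mixing actions of locally compact groups*, Proc. London Math. Soc. 45 (1982).

[15] P. C. Shields, *Almost block independence*, Z. Wahrsch. Verw. Gebiete 49 (1979).

[16] S. Vaes and J. Wahl, *Bernoulli actions of type III$_1$ and $L^2$-cohomology*, Geom. Funct. Anal. 28 (2018); arXiv:1705.00439.
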